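\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage{hyperref}
\usepackage[nameinlink]{cleveref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheoremstyle{pgstyle}{}{}{}{}{}{.}{ }{\textbf{\thmnumber{#2}}\thmnote{ (#3)}}
\theoremstyle{pgstyle}
\newtheorem{pg}[subsection]{}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathscr{#1}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ob}{ob}
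\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\G{\mathbb{G}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\H{\mathrm{H}}
\def\O{\mathcal{O}}
\def\T{\mathcal{T}}
\def\D{\mathfrak{D}}

\begin{document}
\title[$\Br \ms{A}_{g,S} = \Br S$ for $g \ge 8$]{The Brauer groups of $\ms{A}_{g}$ and of Siegel modular varieties in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We prove that, for $g \ge 8$, the moduli stack $\ms{A}_{g,S}$ of principally polarized abelian varieties over a regular scheme $S$ has the same Brauer group as $S$. In particular its Brauer group vanishes over $\Z$ and over finite and algebraically closed fields of characteristic $2$. We also compute the Brauer groups of the Siegel modular varieties of genus $g \ge 8$ and any prime-to-$p$ level over algebraically closed fields of any characteristic $p$, and show that they have no $p$-torsion. \end{abstract}
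\maketitle

\section{Introduction} \label{sec-intro}

Let $\ms{A}_{g,S}$ be the moduli stack of principally polarized abelian schemes of dimension $g$ over a base scheme $S$. We write $\Br$ for $\H^{2}_{\text{\'et}}(-,\G_{m})$. For the stacks over a field considered below this is also the Azumaya Brauer group, since they have finite \'etale covers by quasi-projective schemes (see \cite[\S2]{Shin}).

For $g=1$, Antieau and Meier \cite{AM} showed that $\Br \ms{A}_{1,\Z} = 0$ and that $\Br \ms{A}_{1,k} = 0$ if $k$ is algebraically closed of characteristic not $2$. Shin \cite{Shin} found that in characteristic $2$ the group is $\Z/(2)$. Thus a moduli stack that is smooth over $\Z$ may acquire $p$-torsion Brauer classes in characteristic $p$ which have no counterpart in characteristic $0$. Di Lorenzo and Pirisi \cite{DLP} treated $\ms{A}_{3}$ over fields of characteristic not $2$, and Bartling and Ito \cite{BI} treated stacks of stable curves over $\Z$ and $\ol{\Q}$. In any genus, the prime-to-$p$ part of the geometric Brauer group of $\ms{A}_{g}$ is determined by the cohomology of $\Sp_{2g}(\Z)$. In this paper we determine the $p$-primary part, for all $p$ and all $g \ge 8$.

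\begin{theorem} \label{thm-A} Let $g \ge 8$ and let $S$ be a regular Noetherian scheme. Then $\Br S \to \Br \ms{A}_{g,S}$ is an isomorphism. In particular $\Br \ms{A}_{g,\Z} = 0$, and $\Br \ms{A}_{g,k} = 0$ for every finite or algebraically closed field $k$, including those of characteristic $2$. \end{theorem}

The absence of $p$-torsion persists at every level prime to $p$:

\begin{theorem} \label{thm-B} Let $g \ge 8$, let $k$ be an algebraically closed field of characteristic $p>0$, let $\Gamma \subseteq \Sp_{2g}(\Z)$ be a congruence subgroup of level prime to $p$, and let $X_{\Gamma}$ be the connected Siegel modular stack of level $\Gamma$ over $k$. Then \[ \Br X_{\Gamma} \simeq \H^{3}(\Gamma,\Z)_{\mr{tors}} \otimes \Z[\tfrac{1}{p}] . \] In particular $\Br X_{\Gamma}$ is finite of order prime to $p$. \end{theorem}

Both theorems are deduced from a computation of Hodge cohomology. Over $\mathbb{C}$ the analogous statement follows from Borel's stability theorem \cite{Borel}.

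\begin{theorem} \label{thm-C} In the situation of Theorem~\ref{thm-B} we have $\H^{0}(X_{\Gamma},\Omega^{1}) = \H^{0}(X_{\Gamma},\Omega^{2}) = 0$ and $\dim_{k} \H^{1}(X_{\Gamma},\Omega^{1}) = 1$. \end{theorem}

Some lower bound on $g$ is necessary, by Shin's theorem. We do not expect the bound $8$ to be optimal, and our argument does not decide the cases $2 \le g \le 7$.

The proof of Theorem~\ref{thm-C} does not use $p$-adic Hodge theory, which is why it applies to small primes. We regard a class in $\H^{1}$ as a torsor and restrict it to all Hecke translates of the loci of products of abelian varieties. This shows that near the boundary the torsor is pulled back from genus $g-1$. We then algebraize formal sections along the boundary. For the trivial torsor over $\mathbb{C}$, this step corresponds to the convergence of symmetric formal Fourier--Jacobi series, due to Aoki \cite{Aoki} in genus $2$ and to Bruinier and Raum \cite{BR1,BR2} in general; see also Flores \cite{Flores} and Fan \cite{Fan}. We give a direct proof of the version we need. It uses the one-dimensional Ekedahl--Oort stratum, as does Oort's proof \cite{Oort} that $\ms{A}_{g,\F_{p}}$ is irreducible. In the end everything is reduced to the fact that the modular curves of level $3$ and $4$ have genus $0$.

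The paper is organized as follows.

In \Cref{sec-setup} we fix notation and recall the structure of the boundary. In \Cref{sec-prelim} we prove that several bundles of small weight have no sections. In \Cref{sec-boundary} we describe torsors in a formal neighborhood of the boundary, and in \Cref{sec-alg} we prove the algebraization statement. In \Cref{sec-H1} we show that the Hecke action on $\H^{1}$ is trivial and bound the dimension of $\H^{1}$. In \Cref{sec-brauer} we deduce the three theorems.

\section{Siegel modular varieties and their boundary} \label{sec-setup}

Until \Cref{sec-brauer} we work over an algebraically closed field $k$ of characteristic $p>0$, with a fixed compatible system of prime-to-$p$ roots of unity. The letter $N$ denotes an integer $\ge 3$ prime to $p$. Our reference for this section is \cite[IV, V]{FC}.

\begin{pg}[The tower] \label{tower} Let $X_{g,N}$ be the smooth connected variety of principally polarized abelian varieties with symplectic level $N$ structure. Let $\mathbf{A}$ be the ring of prime-to-$p$ finite ad\`eles. A \emph{symplectic space of genus $g$} is a free $\mathbf{A}$-module $\Lambda$ of rank $2g$ with a perfect alternating form. Let $X_{\Lambda}$ be the scheme of prime-to-$p$ polarized abelian varieties, up to prime-to-$p$ isogeny, with a symplectic isomorphism from the adelic Tate module to $\Lambda$. The group $\Sp(\Lambda)$ acts on $X_{\Lambda}$. A symplectic basis $\beta$ of $\Lambda$ determines principal congruence subgroups $K_{\beta}(N)$ and identifications \[ X_{\Lambda}/K_{\beta}(N) = X_{g,N}, \qquad X_{\Lambda} = \textstyle\varprojlim_{N} X_{g,N} . \] We write $X_{g}$ for $X_{\Lambda}$ when only the genus matters.

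We denote by $E$ (or $E_{\Lambda}$) the Hodge bundle, by $E^{(p)}$ its Frobenius pullback, and by $\omega$ its determinant. A representation $W$ of $\GL_{g}$ over $k$ gives an equivariant vector bundle $W(E)$, also written $W$. We have $\Omega^{1} \simeq \Sym^{2}E$. The cohomology of $W$ on $X_{\Lambda}$ is the colimit of its cohomology at finite level. If $\H^{0}(X_{\Lambda},W) = 0$, then by Hochschild--Serre \begin{equation} \label{eq-descent} \H^{1}([X_{\Lambda}/K],W) = \H^{1}(X_{\Lambda},W)^{K} \end{equation} for every compact open subgroup $K$.

An orthogonal decomposition $\Lambda = U_{1} \oplus \dotsb \oplus U_{n}$ into symplectic spaces gives a morphism $\prod X_{U_{i}} \to X_{\Lambda}$, which we call a \emph{product locus}. Its \emph{type} is the list of genera of the $U_{i}$, and it is \emph{full} if these are all $1$. On a product locus, $E = \bigoplus E_{U_{i}}$. If a vector bundle is a direct sum, the \emph{components} of a torsor under it are the pushouts to the summands. A section of the torsor is the same as a tuple of sections of the components. \end{pg}

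\begin{pg}[The boundary of rank one] \label{rank-one} Let $X^{\ast}_{g,N}$ be the minimal compactification, on which $\omega$ is ample, and let $X^{\mr{tor}}_{g,N}$ be a smooth projective toroidal compactification. Let $X^{+}_{g,N} \subseteq X^{\mr{tor}}_{g,N}$ be the open subscheme where the semiabelian scheme has toric rank $\le 1$. It does not depend on the cone decomposition, and the transition maps and the action of $\Sp(\Lambda)$ extend to these schemes. In genus $1$ we write $\ol{X}$ for $X^{+}$.

A \emph{boundary component} is a connected component of $X^{+}_{g,N} \setminus X_{g,N}$. It is isomorphic to the universal abelian scheme $\pi : \mc{A} \to X_{g-1,N}$. By a \emph{theta bundle} we mean a positive power of the pullback of the Poincar\'e bundle along the graph of the polarization. The conormal bundle $\mc{L}$ of $\mc{A}$ is a theta bundle, and the completion of $X^{+}_{g,N}$ along $\mc{A}$ is \[ \D = \Spf_{\mc{A}} \textstyle\prod_{m \ge 0} \mc{L}^{m} . \] The Hodge bundle on $\D$ is the pullback of a bundle $\mc{G}$ on $\mc{A}$, which is an extension \begin{equation} \label{eq-ext} 0 \to \pi^{\ast}E \to \mc{G} \to \O \to 0 . \end{equation} We have $\mr{R}^{1}\pi_{\ast}\O = E^{\vee}$, and the image in $\H^{0}(E \otimes E^{\vee})$ of the class $\varepsilon$ of \eqref{eq-ext} is a unit times the identity.

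A \emph{torsion section} is a section $z$ of $\mc{A}$ of finite order prime to $p$, defined over $X_{g-1}$. Torsion sections are dense in each fiber, and $z^{\ast}\mc{L}$ is trivial. For each $z$ there are a product locus of type $(g-1,1)$ and a cusp $c$ such that $X_{g-1} \times \ol{X}_{1} \to X^{+}_{g}$ sends $X_{g-1} \times \{c\}$ to $z$. The completion along $X_{g-1} \times \{c\}$ maps to $\D_{z} := \D \times_{\mc{A}} z$ by a prime-to-$p$ Kummer cover. In particular \eqref{eq-ext} splits over $z$. These product loci are permuted by the Heisenberg group, the unipotent radical of the stabilizer in $\Sp(\Lambda)$ of the vanishing cycle. This group acts on the tower of the $\mc{A}$ by torsion translations, and it acts trivially on $X_{g-1}$ and its Hodge bundle.

If $g \ge 2$, a section over $X_{g,N}$ of a $W$-torsor on $X^{+}_{g,N}$ extends to $X^{+}_{g,N}$. Indeed, the leading term of a pole would be a section of $\mc{L}^{-m} \otimes W(\mc{G})$ with $m>0$, and this bundle has no sections on the fibers of $\pi$. The same holds for isomorphisms of torsors, and after taking a product with another variety. \end{pg}

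\begin{pg}[Corners] \label{corners} We choose the cone decomposition so that it contains the regular cone spanned by $x_{1}^{2},\dotsc,x_{g}^{2}$. Let $X^{\square}_{g,N} \supseteq X^{+}_{g,N}$ be the open subscheme corresponding to the $\GL_{g}(\Z)$-translates of the faces of this cone. We call its closed strata \emph{corners}. Each symplectic basis determines a corner, and the closure of each boundary component contains one. The completion along a corner is $\Spf R$, where \[ R = k[\zeta_{ij}^{\pm 1} : i<j][[q_{1},\dotsc,q_{g}]] , \] and the $g$ divisors $q_{i}=0$ belong to boundary components.

The product map $X^{\square}_{a,N} \times X^{\square}_{g-a,N} \to X^{\square}_{g,N}$ is a closed immersion with conormal bundle $E \boxtimes E$. At the standard corner it is given by $\zeta_{ij}=1$ for $i \le a < j$. Translating by the unipotent radical of the Siegel parabolic, we see the following. Given a partition of $\{1,\dotsc,g\}$ and prime-to-$p$ roots of unity $b_{ij}$ for all $i<j$ in different parts, the equations $\zeta_{ij} = b_{ij}$ define a product locus. A Laurent polynomial vanishing at all such points is zero. Hence a Fourier series with coefficients in $k[\zeta_{ij}^{\pm 1}]$ is determined by its restrictions to the product loci attached to any one partition. In particular, the product loci of any given type are Zariski dense. \end{pg}

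\begin{theorem}[{Higher Koecher principle \cite{Lan}}] \label{koecher} For any $W$, the map $\H^{i}(X^{\mr{tor}}_{g,N},W) \to \H^{i}(X_{g,N},W)$ is bijective for $i < g-1$. \end{theorem}

The left side is independent of the cone decomposition. Thus $\H^{0}(X_{g},\O) = k$ for $g \ge 2$, and for $g \ge 3$ every $W$-torsor on $X_{g,N}$ extends to $X^{\square}_{g,N}$.

\section{Preliminary vanishing results} \label{sec-prelim}

The first lemma is a variant of the classical fact that modular forms of small weight are singular.

\begin{lemma} \label{width} Let $h \ge 2$ and let $W$ be a representation of $\GL_{h}$ each of whose weights has a zero coordinate. Then $\H^{0}(X_{h},W)$ embeds in $W^{\SL_{h}(\F_{p})}$. \end{lemma}
\begin{proof} A section $s$ of level $N$ has a Fourier expansion $\sum_{T} c(T)q^{T}$, indexed by positive semidefinite matrices. The function $c$ is equivariant for the principal congruence subgroup $\Delta \subseteq \SL_{h}(\Z)$ of level $N$. On a full product locus, $s$ decomposes according to the weights $\mu$ of $W$. If $\mu_{i}=0$, the $\mu$-component is a regular function on $\ol{X}_{1}$ in the $i$th variable, hence is independent of that variable. By \ref{corners}, $c(T)_{\mu} = 0$ whenever $\mu_{i} = 0$ and $T_{ii} \ne 0$. So $c(T)=0$ if no diagonal entry of $T$ vanishes. Every $T \ne 0$ is $\Delta$-equivalent to such a matrix. Therefore $s$ is determined by $c(0)$, which is fixed by $\Delta$, and $\Delta$ surjects onto $\SL_{h}(\F_{p})$. \end{proof}

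\begin{lemma} \label{H0} \begin{enumerate}[\rm(a)]
\item A tensor product of $n$ factors, each equal to $E$ or $E^{(p)}$, has no nonzero sections on $X_{h}$ if $1 \le n < h$.
\item If $h \ge 4$, then $E^{\vee}$ and $E \otimes E \otimes E^{\vee}$ have no nonzero sections on $X_{h}$. The sections of $E \otimes E^{\vee}$ and of $E^{(p)} \otimes E^{\vee}$ are the multiples of the identity and of the Hasse--Witt map, respectively.
\item $\H^{0}(X_{h},\Omega^{1}) = 0$ if $h \ge 3$, and $\H^{0}(X_{h},\Omega^{2}) = 0$ if $h \ge 5$.
\end{enumerate} \end{lemma}
\begin{proof} We use Lemma~\ref{width}; Frobenius twists do not change the action of $\SL_{h}(\F_{p})$. Let $n<h$, fix $j$, and suppose that $t \in (k^{h})^{\otimes n}$ is fixed by all the transvections $e_{j} \mapsto e_{j}+e_{i}$. We claim that $e_{j}$ does not occur in $t$. Given a monomial $m$ containing $e_{j}$, choose $e_{i}$ not occurring in $m$, and let $m'$ be obtained from $m$ by changing one $e_{j}$ to $e_{i}$. The transvection adds the coefficient of $m$ to that of $m'$, so the coefficient of $m$ is zero. This proves the claim, and (a) follows.

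Now let $\varphi : k^{h} \to (k^{h})^{\otimes n}$ be equivariant, with $n \le 2$. By the claim $\varphi(e_{1}) = c\,e_{1}^{\otimes n}$ for some $c$, so $\varphi(v) = c\,v^{\otimes n}$ for all nonzero $v \in \F_{p}^{h}$. Since $\varphi$ is additive, $c=0$ unless $n=1$. This proves (b).

If $p$ is odd, $\Sym^{2}E$ is a summand of $E \otimes E$. If $p=2$, there are exact sequences \begin{equation} \label{eq-sym} \begin{gathered} 0 \to E^{(2)} \to \Sym^{2}E \to \textstyle\bigwedge^{2}E \to 0, \\ 0 \to \textstyle\bigwedge^{2}E \to E \otimes E \to \Sym^{2}E \to 0 . \end{gathered} \end{equation} As $\Omega^{2} \subseteq \Omega^{1} \otimes \Omega^{1}$, part (c) follows from (a). \end{proof}

\begin{lemma} \label{H1O} If $h \ge 3$, then $\H^{1}(X_{h,N},\O) = \H^{1}(X^{\mr{tor}}_{h,N},\O) = 0$. \end{lemma}
\begin{proof} The two groups agree by Theorem~\ref{koecher}. Frobenius is injective on them because there are no global $1$-forms. They are therefore spanned by $\H^{1}_{\text{\'et}}(X^{\mr{tor}}_{h,N},\F_{p})$. Specialization of fundamental groups is surjective, so the latter group embeds in $\Hom(\Gamma(N),\F_{p})$, where $\Gamma(N) \subseteq \Sp_{2h}(\Z)$ is the principal congruence subgroup. By the congruence subgroup property \cite{BMS}, the profinite completion of $\Gamma(N)$ is a product of pro-$\ell$ groups for $\ell \mid N$ and of the perfect groups $\Sp_{2h}(\Z_{\ell})$ for $\ell \nmid N$. Hence $\Hom(\Gamma(N),\F_{p}) = 0$. \end{proof}

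\begin{lemma} \label{theta} Let $\mc{L}$ be a theta bundle on $\mc{A} \to X_{h}$ and let $W$ be one of $\O$, $E$, $E^{(p)}$, $E \otimes E$. Suppose that $h \ge 2$, and that $h \ge 3$ in the last case. Then $\H^{0}(\mc{A},\mc{L} \otimes \pi^{\ast}W) = 0$. \end{lemma}
\begin{proof} If $W \ne \O$, a section vanishes on every torsion section by Lemma~\ref{H0}(a), so it is zero. If $W = \O$, a section $\vartheta$ is constant on each torsion section. At a corner, $\mc{A}$ is a quotient of $\G_{m}^{h}$ by a group of periods, and $\vartheta$ is a series in $q_{1},\dotsc,q_{h}$ whose coefficients are Laurent polynomials in the $\zeta_{ij}$ and in the coordinates $u$ of $\G_{m}^{h}$. It becomes constant whenever we substitute prime-to-$p$ roots of unity for $u$. So $\vartheta$ is a Laurent polynomial in $u$ with coefficients in $k$. Translation by a nontrivial period preserves the set of exponents of $u$ in $\vartheta$, but it multiplies $\vartheta$ by a nonconstant monomial in $u$. Hence $\vartheta = 0$. \end{proof}

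\section{Torsors near the boundary} \label{sec-boundary}

\begin{pg} \label{hyp} From now on $V$ is one of the following three constructions, to which we attach integers $r$ and $w$: \[ \begin{array}{c|ccc} V(E) & E & E^{(2)} \text{ (only if } p=2) & E \otimes E \\ \hline r & 1 & 1 & 2 \\ w & 1 & 2 & 2 \end{array} \] In genus $1$ we have $V(E) = \omega^{w}$. We will use the hypothesis \begin{equation} \label{eq-hyp} g \ge 2r+4, \text{ and } \H^{1}(X_{g-1},E) = 0 \text{ if } V(E) = E \otimes E. \end{equation} Its second half will follow from the case $V(E) = E$. We put $G := \Sp(\Lambda)$, where $\Lambda$ has genus $g$. \end{pg}

\begin{lemma} \label{constant} Let $\pi : \mc{A} \to X_{h,N}$ be a boundary component in genus $h+1$. \begin{enumerate}[\rm(a)]
\item If $h>r$, then $\H^{0}(\mc{A},\mc{L}^{m} \otimes V(\mc{G})) = 0$ for all $m \ge 0$.
\item If $g = h+1$ satisfies \eqref{eq-hyp}, then $\H^{1}(X_{h,N},V) \to \H^{1}(\mc{A},V(\mc{G}))$ is bijective.
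\end{enumerate} \end{lemma}
\begin{proof} We omit $\pi^{\ast}$ from the notation. For $m>0$, part (a) follows from Lemma~\ref{theta}. The extensions $\mc{G}$ and $\mc{G}^{(p)}$ do not split, since their classes map to nonzero multiples of the identity and of the Hasse--Witt map. So they have no sections, by Lemma~\ref{H0}(a). Finally, there are exact sequences \[ 0 \to E \otimes \mc{G} \to \mc{G} \otimes \mc{G} \to \mc{G} \to 0, \qquad 0 \to E \otimes E \to E \otimes \mc{G} \to E \to 0 , \] which give (a) for $\mc{G} \otimes \mc{G}$.

Since $\pi$ has a section, $\H^{1}(\mc{A},W) = \H^{1}(X_{h,N},W) \oplus \H^{0}(X_{h,N},W \otimes E^{\vee})$ for every $W$. By Lemmas \ref{H0} and \ref{H1O} we get $\H^{1}(\mc{A},\O)=0$. For $W = E$ or $E^{(p)}$, the second summand is spanned by the image of the class of $\mc{G}$ or $\mc{G}^{(p)}$. The long exact sequence now gives (b) when $r=1$.

Let $r=2$. By \eqref{eq-hyp} and \eqref{eq-descent} we have $\H^{1}(X_{h,N},E) = 0$. Hence $\H^{1}(\mc{A},E) = k\varepsilon$ and $\H^{0}(\mc{A},\mc{G}) = \H^{1}(\mc{A},\mc{G}) = 0$. So $\H^{1}(\mc{A},\mc{G} \otimes \mc{G}) = \H^{1}(\mc{A},E \otimes \mc{G})$. The connecting map $\H^{1}(\mc{A},E) \to \H^{2}(\mc{A},E \otimes E)$ sends $\varepsilon$ to $\pm\varepsilon \cup \varepsilon$. On a fiber of $\pi$ this is a unit times $\sum e_{i} \otimes e_{j} \otimes (e_{i}^{\vee} \wedge e_{j}^{\vee})$, which is not zero. Thus $\H^{1}(\mc{A},E \otimes \mc{G}) = \H^{1}(\mc{A},E \otimes E)$, and this equals $\H^{1}(X_{h,N},E \otimes E)$ by Lemma~\ref{H0}(b). \end{proof}

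\begin{lemma} \label{evaluation} Assume \eqref{eq-hyp} and let $m>0$. A class in $\H^{1}(\mc{A},\mc{L}^{m} \otimes V(\mc{G}))$ which vanishes on every torsion section is zero. \end{lemma}
\begin{proof} Put $h = g-1$. The bundle $V(\mc{G})$ has a filtration which splits on torsion sections and whose graded pieces are among $\O$, $E$, $V(E)$. So we may replace $V(\mc{G})$ by one of these pieces $W$. By Lemma~\ref{theta} and Hochschild--Serre, we may also replace the base $X_{h,N}$ by $X_{h}$.

Let $\mc{W} := \pi_{\ast}\mc{L}^{m}$; the higher direct images vanish. For a suitable $n$ prime to $p$, evaluation on the $n$-torsion sections is injective on every fiber of $\mc{W}$. It gives an exact sequence of vector bundles \[ 0 \to \mc{W} \to \O^{n^{2h}} \to \mc{Q} \to 0 . \] We must show that every section $s$ of $\mc{Q} \otimes W$ lifts to a section of $W^{n^{2h}}$.

Let $Y$ be a product locus of type $(a,h-a)$, where $a = 2$ if $W = \O$ and $a = r+1$ otherwise. Note that $h-a \ge a$. Over $Y$ there is a prime-to-$p$ isogeny $\mc{A}_{1} \times \mc{A}_{2} \to \mc{A}$ from the product of the universal abelian schemes of the factors, and it pulls $\mc{L}^{m}$ back to an external product $\mc{L}_{1} \boxtimes \mc{L}_{2}$ of theta bundles. Hence $\H^{i}(Y,\mc{W} \otimes W)$ is a summand of a sum of groups \[ \H^{i}\big(\mc{A}_{1} \times \mc{A}_{2}, (\mc{L}_{1} \otimes W_{1}) \boxtimes (\mc{L}_{2} \otimes W_{2})\big) . \] Neither factor has sections, by Lemma~\ref{theta}. By the K\"unneth formula these groups vanish for $i=0,1$. So $s|_{Y}$ lifts uniquely to $\H^{0}(Y,W)^{n^{2h}}$. If $W \ne \O$, this group is zero by Lemma~\ref{H0}(a), and $s=0$ by density.

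Suppose that $W = \O$. For each subspace $U$ of genus $2$ we obtain a vector $c(U) \in k^{n^{2h}}$ lifting $s$ on $X_{U} \times X_{U^{\perp}}$. If $U \perp U_{0}$, then $c(U) = c(U_{0})$, because both loci contain $X_{U} \times X_{U_{0}} \times X_{(U \oplus U_{0})^{\perp}}$, on which $\mc{W}$ has no sections. Now let $U$ be the sum of two coordinate hyperbolic planes, and let $\delta$ lie in a root subgroup of $\Sp_{2h}(\mathbf{A})$. Then $U$ and $\delta U$ lie in a sum of three coordinate planes. Since $h \ge 5$, they are orthogonal to a common $U_{0}$. Thus $c(\gamma\delta U) = c(\gamma U)$ for all $\gamma$. The root subgroups generate, so $c(U)$ is independent of $U$. By density this constant vector lifts $s$. \end{proof}

\begin{pg} \label{rho} Assume \eqref{eq-hyp}. Let $x \in \H^{1}(X_{\Lambda},V)$ and let $U \subseteq \Lambda$ have genus $1$. The class $x$ extends to $X_{U^{\perp}} \times \ol{X}_{U}$. There $V(E)$ is the sum of $V(E_{U^{\perp}})$, of $\omega^{w}$ and, if $r=2$, of $E_{U^{\perp}} \otimes \omega$ and $\omega \otimes E_{U^{\perp}}$. By the K\"unneth formula, Lemma~\ref{H1O} and \eqref{eq-hyp}, there is a class \[ \rho_{U}(x) \in \H^{1}(X_{U^{\perp}},V) \] such that the restriction of $x$ to $X_{U^{\perp}} \times C$ is the pullback of $\rho_{U}(x)$ for every affine open $C \subseteq \ol{X}_{U}$. \end{pg}

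\begin{proposition} \label{formal} Assume \eqref{eq-hyp}. Let $\T$ be a $V$-torsor on $X^{+}_{g,N}$ with class $x$. Let $\D$ be the completion along the boundary component containing the image of $X_{U^{\perp}} \times \{c\}$, where $U$ is a coordinate plane and $c$ is a cusp, and let $\mr{pr} : \D \to X_{g-1,N}$ be the projection. \begin{enumerate}[\rm(a)]
\item Let $\T'$ be a torsor with class $\rho_{U}(x)$. There is a unique morphism of torsors \[ \theta : \mr{pr}^{\ast}\T' \to \T|_{\D} \] compatible with the inclusion $V(E) \subseteq V(\mc{G})$.
\item For every $U$ of genus $1$ and every $\gamma \in G$ we have $\rho_{U}(\gamma x) = \rho_{U}(x)$.
\end{enumerate} \end{proposition}
\begin{proof} Let $\mc{S}$ be the difference between $\T|_{\D}$ and the pushout of $\mr{pr}^{\ast}\T'$. We need to show that $\mc{S}$ has a unique section. Uniqueness is Lemma~\ref{constant}(a). By Lemma~\ref{constant}(b), the class of $\T|_{\mc{A}}$ comes from $X_{g-1,N}$, and restriction to $X_{U^{\perp}} \times \{c\}$ shows that it comes from $\rho_{U}(x)$. So $\mc{S}|_{\mc{A}}$ is trivial.

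Let $z$ be a torsion section, and write $\D_{z} = X_{g-1} \times \Spf k[[q]]$. Apply \ref{rho} to the product locus attached to $z$ in \ref{rank-one}. Since the Kummer cover has degree prime to $p$, we find that the class of $\mc{S}$ on each infinitesimal neighborhood of $z$ in $\D_{z}$ is pulled back from $X_{g-1}$. It vanishes on $z$, so it is zero. The bundle $V(\mc{G})|_{\D_{z}}$ is also pulled back from $X_{g-1}$, so every section of $\mc{S}|_{\D_{z}}$ modulo $q^{m}$ lifts modulo $q^{m+1}$.

Now suppose that we have a section of $\mc{S}$ modulo the $m$th power of the ideal of $\mc{A}$. The obstruction to lifting it lies in $\H^{1}(\mc{A},\mc{L}^{m} \otimes V(\mc{G}))$ and vanishes on every torsion section. It is zero by Lemma~\ref{evaluation}. This proves (a).

For (b), we may choose a basis in which $U$ is a coordinate plane. The map $\rho_{U}$ factors through the colimit over $N$ of the groups $\H^{1}(\mc{A},V(\mc{G}))$. By Lemma~\ref{constant}(b), the Heisenberg group of the cusp $c$ acts trivially on this colimit. This holds for every cusp of $\ol{X}_{U}$, and the Heisenberg groups of two opposite cusps generate $G$. \end{proof}

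\section{Algebraization of formal sections} \label{sec-alg}

In this section $g \ge 2$ and $W$ is arbitrary. Let $\T$ be a $W$-torsor on $X_{g,N_{0}} = X_{\Lambda}/K$. We assume that its pullback to $X_{\Lambda}/K_{\beta}(N)$ extends to $X^{\square}_{g,N}$ for all $\beta$ and $N$ with $K_{\beta}(N) \subseteq K$. Such extensions are unique, by \ref{rank-one} and because $X^{\square} \setminus X^{+}$ has codimension $2$.

\begin{definition} Let $\hat{s}$ be a section of $\T$ over the completion of $X^{+}_{g,N_{0}}$ along its boundary. At a corner $c$ of any $X^{\square}_{g,N}$ as above, trivialize $\T$ over $R$. Expanding $\hat{s}$ along the divisor $q_{i}=0$ gives a Fourier series which involves no negative power of $q_{i}$. We say that $\hat{s}$ is \emph{symmetric} if these $g$ series coincide at every corner. Their common value is then a section $f_{c}$ of $\T$ over $R$. \end{definition}

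\begin{proposition} \label{algebraize} Every symmetric formal section comes from a section of $\T$ over $X^{+}_{g,N}$ for some multiple $N$ of $N_{0}$. \end{proposition}

The proof occupies the rest of the section. We often use that two formal sections along a connected closed subset of a smooth variety agree if they agree in one completed local ring.

\begin{lemma} \label{taylor} Let $Y$ be a product locus of type $(g-1,1)$. Choose a basis adapted to it, and put $M := X^{\square}_{g-1,N}$ and $C := \ol{X}_{1,N}$. There is a section $t_{Y}$ of $\T$ over the completion of $X^{\square}_{g,N}$ along $M \times C$ which agrees with $\hat{s}$ at all boundary points of $X^{+}_{g,N}$ lying on $M \times C$. \end{lemma}
\begin{proof} Let $\mc{I}$ be the ideal of $M \times C$. By \ref{corners}, the bundle $\mc{V}_{n} := \mc{I}^{n}/\mc{I}^{n+1} \otimes W$ is a finite sum $\bigoplus_{j} W_{j} \boxtimes \omega^{j}$. The spaces $\H^{0}(M,W_{j})$ are finite-dimensional, by Theorem~\ref{koecher} if $g \ge 3$ and by properness if $g=2$. We construct inductively sections $t_{n}$ modulo $\mc{I}^{n}$ whose expansion at every corner $c$ of $M \times C$ is $f_{c}$.

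Fix a cusp $\infty \in C$ with parameter $q$, and let $C'$ be the affine curve obtained by removing the other cusps. The restriction of $\hat{s}$ to any infinitesimal neighborhood of $X_{g-1,N} \times \{\infty\}$ extends over $M \times \{\infty\}$, because the $f_{c}$ have no poles and every boundary divisor of $M$ contains a corner. It agrees with $t_{n}$ modulo $\mc{I}^{n}$, since the expansions agree. So the obstruction to lifting $t_{n}$ over $M \times C'$, which lies in $\bigoplus_{j} \H^{1}(M,W_{j}) \otimes \H^{0}(C',\omega^{j})$, vanishes modulo every power of $q$. Hence it is zero. Choose a lift $t'$ and put \[ \delta := \hat{s} - t' \in \textstyle\bigoplus_{j} \H^{0}(M,W_{j}) \otimes_{k} k[[q]] . \]

We claim that $\delta$ is algebraic. Let $c'$ be a corner of $M$, and let $D$ be a boundary component of $X^{+}_{g-1,N}$ whose closure contains $c'$. Along $D \times X_{1,N}$ we may also form the difference $\delta' := \hat{s} - t'$. Modulo the $m$th power of the ideal of $D$, it lies in $\bigoplus_{j} \H^{0}(mD,W_{j}) \otimes \H^{0}(X_{1,N},\omega^{j})$. By symmetry, $\delta$ and $\delta'$ have the same expansion at $(c',\infty)$. Each coordinate of each Fourier coefficient at $c'$ is a linear form on $\H^{0}(M,W_{j})$, and we have just seen that it takes $\delta$ to the $q$-expansion of an element of $\H^{0}(X_{1,N},\omega^{j})$. These linear forms span the dual of the finite-dimensional space $\H^{0}(M,W_{j})$. So $\delta$ is a section of $\mc{V}_{n}$ over $M \times C'$.

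Put $t_{n+1} := t'+\delta$. It has expansion $f_{c}$ at every corner above $\infty$. Hence it agrees with $\hat{s}$ along $D \times X_{1,N}$ for every $D$. Hence it has expansion $f_{c}$ at all the other corners, and in particular it extends to $M \times C$. \end{proof}

\begin{lemma} \label{germ} Let $g \ge 3$ and let $y \in X_{\Lambda}(k)$ be superspecial. The image of $t_{Y}$ in the completed local ring at $y$ is the same for all product loci $Y$ of type $(g-1,1)$ through $y$. \end{lemma}
\begin{proof} Let $Y \ne Y'$ be two such loci. Pull $t_{Y}$ and $t_{Y'}$ back to a common level. It suffices to find an irreducible subvariety $S$ through $y$ which lies over both loci and whose closure in $X^{+}$ meets the boundary. At such a boundary point both sections equal $\hat{s}$.

Let $A$ be the abelian variety at $y$ and let $E_{0}$ be a supersingular elliptic curve. Then $\Hom(E_{0},A) \otimes \Z_{(p)}$ is a unimodular hermitian module of rank $g$ over the local ring $\mr{End}(E_{0}) \otimes \Z_{(p)}$, whose residue field is $\F_{p^{2}}$. The loci through $y$ correspond to lines spanned by vectors of unit norm; let $v,v'$ give $Y,Y'$. Suppose that a vector $u$ of unit norm is orthogonal to both. Then we may take for $S$ the modular curve obtained by deforming only the elliptic factor given by $u$. Such a $u$ exists if $g \ge 4$, because a hyperplane in a nondegenerate hermitian space of dimension $g-1 \ge 3$ over $\F_{p^{2}}$ is not totally isotropic. It also exists if $g=3$ and $v \perp v'$.

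In the remaining case $g=3$, and we let $S$ be a component through $y$ of the intersection of the preimages of the two loci. Then $\dim S \ge 4+4-6 = 2$. Over $S$ the abelian scheme has two distinct elliptic factors. They are not orthogonal, hence they are isogenous. So over a normal finite cover $S'$ of $S$ the abelian scheme is isogenous to $E_{1}^{2} \times E_{2}$, where $E_{1}$ is the elliptic factor of $Y$ and $E_{2}$ is an elliptic curve. Suppose that on some curve in $S'$ the invariant $j(E_{1})$ is constant and $j(E_{2})$ is not. Then at a pole of $j(E_{2})$ the toric rank is $1$, and we are done.

Otherwise $j(E_{2})$ is constant on each component $F$ of each fiber of $j(E_{1})$. We have $\dim F \ge 1$, and the abelian surface factor of $Y$ defines a quasi-finite map from $F$ to the moduli of abelian surfaces. These surfaces are quotients of bounded degree of the constant surface $E_{1} \times E_{2}$. An abelian surface which is not supersingular has only finitely many subgroup schemes of a given order. So $E_{1} \times E_{2}$ is supersingular on $F$, and $\dim F \le 1$. As this holds for every $F$, the function $j(E_{1})$ takes finitely many values. Thus $F = S'$, which contradicts $\dim S \ge 2$. \end{proof}

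\begin{pg}[Proof of Proposition~\ref{algebraize}] Let $d = g(g+1)/2$. Suppose that $d-1$ sections of a power of $\omega$ have as common zero set a curve in $X^{\ast}_{g,N}$, that the preimage $Z$ of this curve in $X^{\mr{tor}}_{g,N}$ lies in $X^{+}_{g,N}$, and that $\T$ has a formal section along $Z$. We claim that this section is algebraic. Two more sections give a proper surjection $X^{\mr{tor}}_{g,N} \to \P^{d}$, finite on $X^{\ast}_{g,N}$, for which $Z$ is the preimage of a line. By Hironaka and Matsumura \cite[2.7, 3.3]{HM}, every formal rational function along the preimage of a line under a proper surjection from a variety to $\P^{d}$ is a rational function. So our section is a rational section of $\T$ which is regular near $Z$. The closure of any divisor of $X_{g,N}$ meets $Z$. Hence the section has no poles on $X_{g,N}$, and it extends to $X^{+}_{g,N}$ by \ref{rank-one}.

Let $g=2$. Igusa's form $\chi_{10}$ \cite{Igusa}, which is the discriminant on Jacobians, vanishes exactly on the boundary and on the locus of products of principally polarized elliptic curves. We take a power of $\chi_{10}$ and a general second section, which does not vanish at the zero-dimensional cusps. Then $Z$ lies in the union of the boundary components and of finitely many loci $Y$. These $Y$ are disjoint away from the boundary. By Lemma~\ref{taylor}, the sections $t_{Y}$ and $\hat{s}$ glue to a formal section along $Z$. Its algebraization equals $\hat{s}$ on every boundary component, since $Z$ meets each of them.

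Let $g \ge 3$, and let $Z$ be the union of the Ekedahl--Oort strata of dimension $\le 1$. By Boxer's generalized Hasse invariants \cite[\S\S1.5--1.6]{Boxer}, the union of the strata of dimension $<i$ in $X^{\ast}_{g,N}$ is the zero set of a section of a power of $\omega$ on the union of the strata of dimension $\le i$. Lifting powers of these sections, we see that $Z$ is cut out by $d-1$ sections. It has $p$-rank $0$, so it does not meet the boundary. Its components meet only at superspecial points, since the strata are smooth.

By \cite[\S\S7--8]{Oort}, each component of $Z$ is the image of a family $(E_{0}^{g} \times \P^{1})/\alpha_{p}$ attached to a polarization of $E_{0}^{g}$ with kernel $\alpha_{p}^{2}$. The hermitian form of this polarization has rank $g-2>0$ over $\F_{p^{2}}$, so it represents a unit. Hence the family has an elliptic factor up to prime-to-$p$ isogeny, and it lies in a product locus $Y$ of type $(g-1,1)$. Up to the action of $K$, finitely many $Y$ suffice. After increasing $N$, the $t_{Y}$ therefore give a formal section along each component of $Z$. These sections glue by Lemma~\ref{germ}. The algebraization has the same germ as $t_{Y}$ at any superspecial point of any $Y$. So it equals $t_{Y}$ for all $Y$, and hence it equals $\hat{s}$. \qed \end{pg}

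\section{The computation of $\H^{1}$} \label{sec-H1}

We assume \eqref{eq-hyp} until Theorem~\ref{H1}.

\begin{proposition} \label{trivial} The group $G$ acts trivially on $\H^{1}(X_{\Lambda},V)$. \end{proposition}
\begin{proof} Let $y = \gamma x - x$, and let $\T$ be a torsor at finite level with class $y$. By Proposition~\ref{formal}(b) we have $\rho_{U}(y) = 0$ for all $U$. So $y$ vanishes on every product locus of type $(g-1,1)$, and Proposition~\ref{formal}(a) gives a formal section $\hat{s}$ of $\T$ along the boundary. By Proposition~\ref{algebraize}, it suffices to show that $\hat{s}$ is symmetric.

Fix a corner and indices $i \ne j$. Since $g \ge 2r+4$, we may partition $\{1,\dotsc,g\}$ into two parts of sizes $a,b \ge r+2$ which separate $i$ from $j$. Let $Y = X_{a} \times X_{b}$ be any of the corresponding product loci of \ref{corners}. By Lemma~\ref{H0}(a) we have $\H^{0}(Y,V) = 0$ and \[ \H^{1}(Y,V) = \H^{1}(X_{a},V) \oplus \H^{1}(X_{b},V) . \] The first component of $y|_{Y}$ is detected on $X_{a} \times \{\mr{pt}\}$ for any point of $X_{b}$. Choosing a point with an elliptic factor, we see that it is zero. The second component is zero in the same way. Thus $\T|_{Y}$ has a unique section $s$.

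The section $s$ extends to $X_{a}^{+} \times X_{b}$ and to $X_{a} \times X_{b}^{+}$. Along the boundary of either, formal sections of $\T$ are unique, by Lemma~\ref{H0}(a) and by Lemma~\ref{constant}(a) with $h = a-1$ or $b-1$. So the expansions of $\hat{s}$ along $q_{i}=0$ and along $q_{j}=0$ both restrict on $Y$ to the expansion of $s$. By \ref{corners} they are equal. \end{proof}

\begin{pg}[Descent to smaller genus] \label{descent} Let $x \in \H^{1}(X_{\Lambda},V)$ and let $\T$ be a torsor with class $x$. It has no automorphisms, so by Proposition~\ref{trivial} it has a unique $G$-equivariant structure, and it descends to every level $N$.

For a symplectic space $U$, put $X'_{U} := \ol{X}_{U}$ if $U$ has genus $1$ and $X'_{U} := X_{U}$ otherwise. Then $\H^{0}(X'_{U},\O) = k$. Given a symplectic subspace $U \subseteq \Lambda$, consider the $V(E_{U})$-component of $\T$ on $X_{U} \times X'_{U^{\perp}}$. One of $U$ and $U^{\perp}$ has genus $\ge 3$, so \[ \H^{0}(X_{U},V) \otimes \H^{1}(X'_{U^{\perp}},\O) = 0 . \] Hence the direct image of this component on $X_{U}$ is a $V$-torsor $\T_{U}$, and the component is the pullback of $\T_{U}$. The same construction at level $N$ extends $\T_{U}$ to $X^{\square}$, for every basis of $U$. The family $(\T_{U})_{U}$ is $G$-equivariant, and $\T_{\Lambda} = \T$. \end{pg}

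\begin{pg}[Mixed components] \label{mixed} In this paragraph $V(E) = E \otimes E$. Let $U$ have genus $1$. On $X_{U^{\perp}} \times \ol{X}_{U}$, the components of $\T$ for $E_{U^{\perp}} \otimes E_{U}$ and $E_{U} \otimes E_{U^{\perp}}$ have unique sections $m_{U}$ and $m'_{U}$. This is because $\H^{0}(X_{g-1},E) = \H^{1}(X_{g-1},E) = 0$.

On a full product locus $\prod X_{U_{i}}$, both $m_{U_{j}}$ and $m'_{U_{i}}$ induce a section of the $E_{U_{i}} \otimes E_{U_{j}}$-component, for $i \ne j$. We claim that these two sections agree, and we denote them by $m_{ij}$. Group the planes as $\Lambda = A \oplus B$, with $U_{i} \subseteq A$, $U_{j} \subseteq B$, and both genera $\ge 2$. By Lemma~\ref{H0}(a) and the K\"unneth formula, the $E_{A} \otimes E_{B}$-component on $X_{A} \times X_{B}$ has a section $m$. On $X_{A} \times X_{B \cap U_{j}^{\perp}} \times X_{U_{j}}$, the $E_{A} \otimes E_{U_{j}}$-component has at most one section, so $m$ and $m_{U_{j}}$ induce the same one. The same argument compares $m$ with $m'_{U_{i}}$, which proves the claim. \end{pg}

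\begin{pg}[The invariant in genus one] \label{ob} Let $U$ have genus $1$ and let $c$ be a cusp of $\ol{X}_{U}$. The torsor $\T_{U^{\perp}}$ has class $\rho_{U}(x)$. Restrict the morphism $\theta$ of Proposition~\ref{formal} to the completion of $X_{U^{\perp}} \times \ol{X}_{U}$ along $X_{U^{\perp}} \times \{c\}$. In terms of components it has the form \begin{equation} \label{eq-theta} \theta(t) = (t,\, m_{U},\, m'_{U},\, \varphi_{c}) , \end{equation} where the two middle entries occur only if $r=2$. The first three entries are forced, since $V$ and $E$ have no sections on $X_{U^{\perp}}$. The last entry $\varphi_{c}$ is independent of $t$ and constant along $X_{U^{\perp}}$, so it is a formal section of $\T_{U}$ at $c$. Since $\theta$ is unique, it is compatible with changes of level and with the action of $G$. So the family $(\varphi_{c})$ is $G$-equivariant.

Put $(\ell,N) = (3,3)$ if $p=2$, and $(\ell,N) = (2,4)$ if $p$ is odd. Then $C := \ol{X}_{1,N}$ has genus $0$. Let $\Sigma$ be its divisor of cusps, so that $\omega^{2}(-\Sigma) = \Omega^{1}_{C}$ and $\H^{0}(C,\omega^{w}(-\Sigma)) = 0$. The local sections of $\T_{U}$ which take the value $\varphi_{c}(c)$ at each cusp $c$ form a torsor under $\omega^{w}(-\Sigma)$. Its class \[ \ob(x) \in \H^{1}(C,\omega^{w}(-\Sigma))^{\SL_{2}(\Z/(N))} \] depends linearly on $x$. \end{pg}

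\begin{proposition} \label{injective} If $\ob(x) = 0$, then $x=0$. \end{proposition}
\begin{proof} We first treat genus $1$. By assumption $\T_{U}$ has a section $s$ over $C$ with the prescribed values at the cusps. It is unique, hence it is invariant under the stabilizer $K_{0} \subseteq \Sp(U)$ of the standard lattice. Let $K_{1}$ be the stabilizer of a lattice which contains the standard one with index $\ell$. Its principal congruence subgroup $K_{1}(N)$ is normal in $K_{1}$ and contained in $K_{0}$, and $\ol{X}_{U}/K_{1}(N) \simeq C$. For $\gamma \in K_{1}$, the difference $\gamma s - s$ is therefore a cusp form of weight $w$ on $C$, so it is zero. Thus $s$ is invariant under the group generated by $K_{0}$ and $K_{1}$, which contains $\SL_{2}(\Q_{\ell})$.

At a cusp $c$, the power series $s - \varphi_{c}$ is then unchanged when $q$ is multiplied by any root of unity of $\ell$-power order. It is therefore constant, and hence zero. So we have a $G$-equivariant family of sections $s_{U}$ of the $\T_{U}$, for $U$ of genus $1$, whose expansions at the cusps are the $\varphi_{c}$.

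Now let $U = U_{1} \oplus \dotsb \oplus U_{a}$, with each $U_{i}$ of genus $1$. Consider the pullback of $\T_{U}$ to $\prod X_{U_{i}} \times X'_{U^{\perp}}$. The sections $s_{U_{i}}$, together with the $m_{ij}$ if $r=2$, are sections of its components. They are constant along $X'_{U^{\perp}}$, so they define a section of $\T_{U}$ over $\prod X_{U_{i}}$. We call it the \emph{standard} section. We prove the following by induction on $a$: \begin{quote} For each $U$ of genus $a$, the torsor $\T_{U}$ has a section $s_{U}$ whose restriction to every full product locus of $X_{U}$ is standard. \end{quote} By density such a section is unique, hence it is $\Sp(U)$-invariant and descends to every level. The case $a=1$ has been done, and the case $a=g$ says that $x=0$.

Let $a \ge 2$, and let $\D_{U}$ be the completion of $X^{+}_{a,N}$ along a boundary component. Write $U = U_{0} \oplus U_{a}$, where the coordinate plane $U_{a}$ contains the vanishing cycle. A point of $X_{U^{\perp}}$ gives a map from $\D_{U}$ to the corresponding completion $\D$ in genus $g$. Pull $\theta$ back along this map and take the $V(E_{U})$-component. The composite $V(E_{U_{0}} \oplus E_{U^{\perp}}) \to V(E_{\Lambda}) \to V(E_{U})$ factors through $V(E_{U_{0}})$, so we obtain a morphism \[ \theta_{U} : \mr{pr}^{\ast}\T_{U_{0}} \to \T_{U}|_{\D_{U}} . \] Put $\hat{s} := \theta_{U}(s_{U_{0}})$ on each boundary component.

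Consider a full product locus of $X_{U}$, and let one of its factors tend to a cusp. By \eqref{eq-theta}, the induction hypothesis, and the case of genus $1$, the restriction of $\hat{s}$ to this locus is the expansion of the standard section. So at any corner the $a$ expansions of $\hat{s}$ have the same restriction to every full product locus. By \ref{corners}, $\hat{s}$ is symmetric. Proposition~\ref{algebraize} gives a section $s_{U}$ extending $\hat{s}$. On each full product locus $s_{U}$ agrees with the standard section near the boundary, hence everywhere. \end{proof}

\begin{theorem} \label{H1} We have $\H^{1}(X_{g},E) = 0$ for $g \ge 6$, and $\dim_{k} \H^{1}(X_{g},\Omega^{1}) \le 1$ for $g \ge 8$. \end{theorem}
\begin{proof} First let $V(E)=E$ and $g \ge 6$, so that \eqref{eq-hyp} holds. By Serre duality the target of $\ob$ is the space of invariant linear forms on $\H^{0}(C,\omega)$. If $p$ is odd, it is zero because $-1$ acts by $-1$. If $p=2$, then $\omega$ has degree $1$ on $C \simeq \P^{1}$. A nonzero invariant form would be evaluation at a point fixed by $\SL_{2}(\Z/(3))$, with trivial action on the fiber of $\omega$. But such a point is an elliptic curve with an automorphism of order $3$, and this automorphism acts nontrivially on $\omega$. By Proposition~\ref{injective} we get $\H^{1}(X_{g},E)=0$.

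Now let $g \ge 8$. Then \eqref{eq-hyp} holds for all three choices of $V$. When $w=2$, the target of $\ob$ lies in $\H^{1}(C,\Omega^{1}_{C}) = k$. So $\H^{1}(X_{g},E \otimes E)$ has dimension $\le 1$, and this finishes the proof for odd $p$.

Let $p=2$. Then $\H^{1}(X_{g},E^{(2)})$ also has dimension $\le 1$, and by \eqref{eq-sym} it suffices to show that $\H^{1}(X_{g},\bigwedge^{2}E) = 0$. This group injects into $\H^{1}(X_{g},E \otimes E)$, by Lemma~\ref{H0}(c). Let $x$ be in its image. For $U$ of genus $1$, the composite $\bigwedge^{2}E \to E \otimes E \to E_{U} \otimes E_{U}$ is zero. So $\T_{U}$ has an $\Sp(U)$-invariant section $s_{0}$ over $\ol{X}_{U}$. The square of the Hasse invariant is an invariant section of $\omega^{2}$ which does not vanish at the cusps. After adding a multiple of it to $s_{0}$, we may assume that $s_{0}$ takes the value $\varphi_{c}(c)$ at one cusp $c$. By equivariance it then does so at all cusps. Thus $\ob(x) = 0$, and $x=0$. \end{proof}

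\section{The Brauer group} \label{sec-brauer}

\begin{pg}[Proof of Theorem~\ref{thm-C}] \label{proof-C} Put $X := X_{\Gamma}$. By Lemma~\ref{H0}(c), \eqref{eq-descent} and Theorem~\ref{H1}, we have $\H^{0}(X,\Omega^{1}) = \H^{0}(X,\Omega^{2}) = 0$ and $\dim_{k} \H^{1}(X,\Omega^{1}) \le 1$. Let $\mr{Z}^{1}$ and $\mr{B}^{2}$ be the sheaves of closed $1$-forms and exact $2$-forms, let $\iota : \mr{Z}^{1} \to \Omega^{1}$ be the inclusion, and let $\mr{C}$ be the Cartier operator. We have $\H^{2}_{\mr{fppf}}(X,\mu_{p}) = \H^{1}_{\text{\'et}}(X,\Omega^{1}_{\log})$, and there are exact sequences of \'etale sheaves \begin{equation} \label{eq-cartier} 0 \to \Omega^{1}_{\log} \to \mr{Z}^{1} \xrightarrow{\iota - \mr{C}} \Omega^{1} \to 0, \qquad 0 \to \mr{Z}^{1} \xrightarrow{\iota} \Omega^{1} \to \mr{B}^{2} \to 0 . \end{equation} By the second sequence, $\iota$ is injective on $\H^{1}$. By the first, $\H^{2}_{\mr{fppf}}(X,\mu_{p})$ is the kernel of $\iota - \mr{C}$ on $\H^{1}(X,\mr{Z}^{1})$. Let $k$ act on $\mr{Z}^{1}$ through $p$th powers. Then $\iota$ is $p$-linear and $\mr{C}$ is linear, and the spaces have dimension $\le 1$. So the kernel has at most $p$ elements.

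On the other hand, $X$ receives a map from a complete curve on which $\omega$ has positive degree, for instance a component of the curve $Z$ of \Cref{sec-alg}. So there is a nonzero homomorphism $\Pic X \to \Z$, and $(\Pic X)/(p) \ne 0$. The Kummer sequence \[ 0 \to (\Pic X)/(p) \to \H^{2}_{\mr{fppf}}(X,\mu_{p}) \to (\Br X)[p] \to 0 \] now gives \begin{equation} \label{eq-mup} \H^{2}_{\mr{fppf}}(X,\mu_{p}) = \Z/(p), \qquad (\Br X)[p] = 0 . \end{equation} In particular $\H^{1}(X,\Omega^{1}) \ne 0$. \qed \end{pg}

\begin{pg}[Proof of Theorem~\ref{thm-B}] The group $\Br X_{\Gamma}$ is torsion \cite[2.5]{AM}, and it has no $p$-torsion by \eqref{eq-mup}. Let $\ell \ne p$ be a prime. Over the Witt vectors of $k$, the scheme $X_{g,N}$ is the complement of a relative normal crossings divisor in a smooth proper scheme. Hence its $\ell$-adic cohomology is that of the complex fiber, and by Hochschild--Serre $\H^{i}_{\text{\'et}}(X_{\Gamma},\Z_{\ell}(1)) \simeq \H^{i}(\Gamma,\Z_{\ell})$. By Borel \cite{Borel} we have $\H^{2}(\Gamma,\Q) = \Q$, so $\H^{2}_{\text{\'et}}(X_{\Gamma},\Q_{\ell}(1))$ is spanned by the class of $\omega$. The Kummer sequence then identifies the $\ell$-primary part of $\Br X_{\Gamma}$ with the torsion subgroup of $\H^{3}(\Gamma,\Z_{\ell})$. \qed \end{pg}

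\begin{pg}[Proof of Theorem~\ref{thm-A}] First let $S$ be the spectrum of an algebraically closed field $F$. For $g \ge 4$, the group $\Sp_{2g}(\Z)$ is perfect and $\H_{2}(\Sp_{2g}(\Z),\Z) = \Z$ (see \cite{Putman}). So $\Br \ms{A}_{g,F} = 0$, by Theorem~\ref{thm-B} in positive characteristic and by its proof in characteristic $0$.

We also need the Picard group. It embeds in $\Pic X_{g,N}$, because $\Sp_{2g}(\Z/(N))$ is perfect and the units of $X_{g,N}$ are constant. The group $\Pic X_{g,N}$ is finitely generated, since $\H^{1}(X^{\mr{tor}}_{g,N},\O) = 0$. Moreover $\Pic \ms{A}_{g,F}$ is infinite, and for every prime $\ell$ its quotient by $\ell$ embeds in $\H^{2}_{\mr{fppf}}(\ms{A}_{g,F},\mu_{\ell}) = \Z/(\ell)$. Hence $\Pic \ms{A}_{g,F} \simeq \Z$.

Next let $F$ be separably closed of characteristic $p$, and put $X := \ms{A}_{g,F}$. Then $\Pic X$ is a nonzero subgroup of $\Pic X_{\ol{F}}$, so it is infinite cyclic. To prove that $\Br X = 0$, it suffices to show that $\H^{2}_{\mr{fppf}}(X,\mu_{\ell})$ embeds in $\H^{2}_{\mr{fppf}}(X_{\ol{F}},\mu_{\ell})$ for every prime $\ell$. This is clear for $\ell \ne p$. For $\ell = p$ we use \eqref{eq-cartier} with absolute differentials, for which \[ \Omega^{1}_{X/\F_{p}} = \Omega^{1}_{X/F} \oplus (\O \otimes_{F} \Omega^{1}_{F}) . \] The global absolute $1$-forms and $2$-forms come from $F$, by Theorem~\ref{thm-C}. Since $X$ has an $F$-point and $F$ is separably closed, both sequences in \eqref{eq-cartier} remain exact on global sections. So $\H^{2}_{\mr{fppf}}(X,\mu_{p})$ embeds in $\H^{1}(X,\Omega^{1}_{X/\F_{p}})$. We have $\H^{1}(X,\O) = 0$, by Lemma~\ref{H1O} and because $\Sp_{2g}(\Z/(N))$ is perfect. So the last group is $\H^{1}(X,\Omega^{1}_{X/F})$, which embeds in $\H^{1}(X_{\ol{F}},\Omega^{1})$. This proves the required injectivity.

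Now let $F$ be any field. Over a separable closure of $F$, the units of $\ms{A}_{g}$ are constant, the Brauer group is zero, and the Picard group is $\Z$. The Galois action on the Picard group is trivial because it fixes $\omega$. So the Hochschild--Serre spectral sequence shows that $\Br F \to \Br \ms{A}_{g,F}$ is surjective. It is injective because $\ms{A}_{g}$ has a point over every field.

Finally let $S$ be regular and connected, with function field $F$. The groups $\Br S$ and $\Br \ms{A}_{g,S}$ embed in $\Br F = \Br \ms{A}_{g,F}$, by \cite[2.5]{AM}. Let $\alpha \in \Br F$ be a class whose pullback extends to $\ms{A}_{g,S}$. We must show that $\alpha \in \Br S$. By purity \cite{Ces}, it suffices to show that $\alpha \in \Br \O_{S,s}$ for every point $s$ of codimension $1$. Over any local ring there is an elliptic curve, since the curves $y^{2}+y=x^{3}$ and $y^{2}=x^{3}-x$ have coprime discriminants. Pulling the extended class back along the $g$th power of such a curve gives a class in $\Br \O_{S,s}$ whose image in $\Br F$ is $\alpha$. \qed \end{pg}

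\end{document}
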